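\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb, fullpage}

\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\PP{\mathfrak{P}}
\def\GG{\mathcal{G}}
\def\g{\mathfrak{g}}
\def\cor{\mathrm{cor}}
\def\Gal{\mathrm{Gal}}
\def\Ad{\mathrm{Ad}}
\def\ad{\mathrm{ad}}
\def\End{\mathrm{End}}
\def\Spin{\mathrm{Spin}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}

\title{A Torsor with a Zero-Cycle of Degree One\\ and No Rational Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For many connected linear algebraic groups, a torsor that has points over finite extensions of coprime degrees is known to have a rational point. Serre asked whether this holds for all of them. This paper shows that it does not. In every characteristic other than $2$, a form of the central product of three copies of $\Spin_8$ has a non-trivial torsor that splits over a quadratic extension and over a cubic extension. The obstruction to a rational point is a Galois cohomology class obtained from the lift of the commutator map to the simply connected cover.
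\end{abstract}

\section{Introduction}

Let $\GG$ be a smooth connected linear algebraic group over a field $F$, and let $X$ be a $\GG$-torsor. Suppose that $X$ has points over finite extensions $F_1,\dots,F_m$ of $F$ whose degrees have greatest common divisor $1$, so that $X$ carries a zero-cycle of degree one. A question of Serre, which goes back to 1962 \cite{Se62}, asks whether $X$ must then have an $F$-point. Equivalently, it asks whether the map
\[ H^1(F,\GG)\longrightarrow \prod_i H^1(F_i,\GG) \]
has trivial kernel. This paper answers the question in the negative (Theorem \ref{thm:main}). In every characteristic other than $2$ there is a semisimple group $\GG$, and a $\GG$-torsor with a point over a quadratic extension, a point over a cubic extension, and no rational point. (Any odd prime may be used in place of $3$.) Table \ref{summary} compares this with the principal positive results.

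\begin{table}[ht]
\centering
\caption{Serre's question in characteristic $\neq 2$}
\medskip
\begin{tabular}{|l|c|c|}
\hline
Hypothesis & Answer & Source \\
\hline\hline
$F$ a number field & yes & \cite{Sa} \\
\hline
$\GG$ the unitary group of an algebra with involution & yes & \cite{BL} \\
\hline
$\GG$ simply connected or adjoint, of classical type & yes & \cite{Bl} \\
\hline
$\GG$ reductive, with all factors of type $A$, $B$ or $C$ & yes & \cite{Bh} \\
\hline
$\GG$ semisimple of type $D_4\times D_4\times D_4$ & no & Theorem \ref{thm:main} \\
\hline
\end{tabular}
\label{summary}
\end{table}

The table shows that a semisimple counterexample of classical type needs a factor of type $D_n$ with $n\geq 4$, and can be neither simply connected nor adjoint. The group used here is geometrically the quotient of $\Spin_8^3$ that identifies the three centers. It is not absolutely almost simple, and the example does not decide the question for such groups (for instance those of type $E_8$; see \cite{Se95}).

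Counterexamples were already known to two broader statements. Florence \cite{Fl} and Parimala \cite{Pa} found homogeneous spaces, with non-trivial stabilizers, that have a zero-cycle of degree one and no rational point. Totaro \cite{To} asked whether a zero-cycle of degree $d$ forces a point of degree dividing $d$, and Gordon-Sarney and Suresh \cite{GS} disproved this for torsors with $d>1$. I know of no earlier counterexample for torsors with $d=1$.

One ingredient, the lifted commutator, is suggested by Krepski's work on pre-quantization \cite{Kr}. The commutator map $\phi$ of a semisimple group $G$ has a canonical lift $\tilde\phi$ to the simply connected cover $\tilde G$. Krepski applies this lift to singular cohomology, and obtains a torsion class that obstructs the pre-quantization of moduli spaces of flat bundles. Here the lift is applied to Galois cohomology. In the adjoint group of type $D_4$, a maximal torus $T$ is normalized by an element $x_0$ for which $t\mapsto\phi(t,x_0)$ is an isogeny of degree four, while $t\mapsto\tilde\phi(t,x_0)$ is an \emph{isomorphism} onto the maximal torus of $\tilde G$. (Commutators of this shape go back to Got\^o \cite{Go}.) There is therefore room for a class in $H^1(k,T)$ that is killed by the commutator but not by its lift.

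The argument has three steps. Section \ref{sec:cycles} uses a dihedral extension to produce torsors that have zero-cycles of degree one. Section \ref{sec:obstruction} attaches such a torsor to a class $c\in H^1(k,T)$ whose image under the commutator dies over a quadratic extension. Theorem \ref{thm:obstruction} shows that the torsor has no rational point unless the lifted commutator kills $2c$. Section \ref{sec:class} then constructs a class for which it does not.

Several other ingredients are borrowed. Bhaskhar \cite{Bh} related Serre's question to the norm principle of \cite{BM}, which suggests looking at corestrictions of boundary classes in type $D_n$; for the norm principle in that type see \cite{BCM} and \cite{Sc}. Controlling rational points by passing to iterated Laurent series goes back to Platonov \cite{Pl}, and the use of finite abelian subgroups for such purposes is developed in \cite{RY}, \cite{CS} and \cite{ORS}. The generic torsors of Section \ref{sec:class} belong to the theory of tori of Colliot-Th\'el\`ene and Sansuc \cite{CTS}, and their orders were studied by Merkurjev \cite{Me}. The proofs below use only standard facts about Galois cohomology \cite{SeGC} and reductive groups.

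\section{Preliminaries} \label{sec:prelim}

Fix an odd prime $\ell$ and an algebraically closed field $k_0$ of characteristic different from $2$. Until Theorem \ref{thm:main}, all fields contain $k_0$. The separable closure of a field $k$ is denoted $k_s$, and its absolute Galois group $\Gal(k)$. Commutative cohomology groups are written additively. The restriction of a class $\xi$ to an extension $k'$ is written $\xi_{k'}$, and $\cor$ denotes corestriction. The class of a left torsor $P$ under a torus is that of the cocycle $(s_\sigma)$ defined by $\sigma(p)=s_\sigma p$, for any $p\in P(k_s)$.

Let $G$ be an adjoint semisimple group over $k$. Let $\tilde G$ be its simply connected cover, and assume that the center $Z$ of $\tilde G$ is \'etale. A lift of $g\in G(k_s)$ to $\tilde G(k_s)$ is denoted $\tilde g$. The boundary map
\[ \delta:G(k)\to H^1(k,Z),\qquad \delta(g)=[\sigma\mapsto\sigma(\tilde g)\tilde g^{-1}], \]
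is a homomorphism whose kernel is the image of $\tilde G(k)$.

\begin{defn} The \emph{lifted commutator} is the morphism $\tilde\phi:G\times G\to\tilde G$ given by $\tilde\phi(a,b)=\tilde a\tilde b\tilde a^{-1}\tilde b^{-1}$.
\end{defn}

The next two facts are immediate from the definition.

\begin{fact}[Tori] \label{fact:tori} Let $T\subset G$ be a maximal torus with preimage $\tilde T\subset\tilde G$, and let $n$ normalize $T$, with image $u$ in the Weyl group. Then $\tilde\phi(t,n)=\tilde t\,u(\tilde t)^{-1}$ for $t\in T$. Thus $\tilde\phi(\,\cdot\,,n)$ is the homomorphism $T\to\tilde T$ that induces $1-u$ on cocharacters.
\end{fact}

\begin{fact}[Twisting] \label{fact:twist} Let $(c_\sigma)$ be a cocycle with values in $G(k_s)$, and let $\sigma*\tilde g=c_\sigma\sigma(\tilde g)c_\sigma^{-1}$ be the twisted Galois action on $\tilde G(k_s)$. If $g\in G(k)$, then
\[ (\sigma*\tilde g)\,\tilde g^{-1}=\tilde\phi(c_\sigma,g)\cdot\sigma(\tilde g)\tilde g^{-1}. \]
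\end{fact}

The root system $D_4$ is most conveniently described by quaternions. Give the rational Hamilton quaternions the inner product $\langle p,q\rangle=\mathrm{Re}(\bar pq)$, for which $1,i,j,ij$ is an orthonormal basis, and call $\langle q,q\rangle$ the norm of $q$. Let $\O$ be the Hurwitz order, spanned by this basis and $\frac12(1+i+j+ij)$. Let $\PP\subset\O$ be the set of elements of even norm, and put
\[ \pi=1-i. \]

\begin{fact}[see \cite{CoSl}] $\PP$ is a two-sided ideal of index $4$ in $\O$, with $\PP=\pi\O=\bar\pi\O$ and $\PP^2=2\O$. It is the root lattice of type $D_4$, whose roots are the elements of norm $2$, and $\O$ is the dual lattice. The Weyl group $W$ consists of the signed permutations of the basis with an even number of sign changes.
\end{fact}

Let $\tilde G_0=\Spin_8$ over $k_0$, with center $Z\cong\Z/2\times\Z/2$ and adjoint group $G_0$. Let $\tilde T_0$ and $T_0$ be corresponding maximal tori. Their cocharacter lattices are $\PP$ and $\O$ respectively. Let $w$ be left multiplication by $i$, and let $Q$ be the group of right multiplications by $\pm1,\pm i,\pm j,\pm ij$. In coordinates one sees that $w\in W$ and $Q\subset W$. The group $Q$ is a quaternion group of order $8$ that commutes with $w$, and each of its non-trivial subgroups contains $-1$. Choose a representative $x_0\in G_0(k_0)$ of $w$, and let
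\[ E=\{t\in T_0: w(t)=t\}. \]

\begin{lemma} \label{lemma:D4}
\begin{enumerate}
\item[(a)] $\tilde\phi(\,\cdot\,,x_0):T_0\to\tilde T_0$ is an isomorphism. Its composite with $\tilde T_0\to T_0$ is left multiplication by $\pi$.
\item[(b)] $E\cong\Z/2\times\Z/2$ is the image of the $2$-torsion subgroup $\tilde T_0[2]$. The group $Q$ acts trivially on $E$, and no root is trivial on $E$.
\item[(c)] The only elements of $W$ that act trivially on $\tilde T_0[2]$ are $\pm1$.
\item[(d)] There is a finite subgroup $\Gamma\subset G_0(k_0)$ that normalizes $T_0$, centralizes $x_0$ and $E$, and has image $Q$ in $W$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) By Fact \ref{fact:tori}, the map on cocharacters is left multiplication by $\pi$, which is a bijection $\O\to\PP$.

(b) The group $E$ is the kernel of $\pi$ on $T_0$. Since $\bar\pi\pi=2$, it lies in $T_0[2]=\O/2\O$, where it equals $\PP/2\O$. This is the image of $\tilde T_0[2]=\PP/2\PP$. For $q\in\{\pm1,\pm i,\pm j,\pm ij\}$ one has $q-1\in\PP$, so $\PP(q-1)\subset2\O$ and $Q$ acts trivially. For each root $\alpha$ there is a root $\beta$ with $\langle\alpha,\beta\rangle=1$, and $\alpha$ takes the value $-1$ on the class of $\beta$ in $E$.

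(c) Suppose $u$ acts trivially on $\PP/2\PP$, and let $\alpha$ be a root. Non-zero elements of $2\PP$ have norm at least $8$, so $u\alpha=\pm\alpha$. The sign is the same for two roots that are not orthogonal, and hence for all roots.

(d) Let $\Gamma$ consist of the elements that normalize $T_0$, commute with $x_0$, and map into $Q$. The kernel of $\Gamma\to Q$ is $E$, so $\Gamma$ is finite, and it centralizes $E$ by (b). Let $n$ represent an element of $Q$. Then $nx_0n^{-1}=sx_0$ for some $s\in T_0$. As $1-w$ is an isogeny, there is $t\in T_0$ with $t\,w(t)^{-1}=s^{-1}$. Then $tn$ commutes with $x_0$, so $\Gamma\to Q$ is onto.
\end{proof}

\section{Torsors with a zero-cycle of degree one} \label{sec:cycles}

In this section $G$ is any adjoint group over a field $F$ such that the center $Z$ of $\tilde G$ is killed by $2$. Let $N/F$ be a Galois extension whose group is dihedral of order $2\ell$. Let $K\subset N$ be the quadratic subextension, and let $L\subset N$ be a subextension of degree $\ell$. Write $R_{L/F}$ for Weil restriction.

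\begin{defn} \label{defn:group} Let $Z^1$ be the kernel of the norm map $R_{L/F}(Z_L)\to Z$, and put
\[ \GG=R_{L/F}(\tilde G_L)/Z^1. \]
This is a connected semisimple group, and the norm identifies its center with $Z$. For $\eta\in H^1(F,Z)$, let $X_\eta$ be a $\GG$-torsor whose class is the image of $\eta$ in $H^1(F,\GG)$.
\end{defn}

Over $F_s$, the group $\GG$ is the quotient of $\tilde G^\ell$ by $\{(z_1,\dots,z_\ell)\in Z^\ell:\prod z_i=1\}$.

\begin{lemma} \label{lemma:criterion} Let $F'$ be an extension of $F$, and put $L'=L\otimes_FF'$. Then $X_\eta$ has an $F'$-point if and only if $\eta_{F'}=\cor_{L'/F'}\,\delta(g)$ for some $g\in G(L')$.
\end{lemma}

\begin{proof} The central extension $1\to Z\to\GG\to R_{L/F}(G_L)\to1$ gives an exact sequence
\[ G(L')\longrightarrow H^1(F',Z)\longrightarrow H^1(F',\GG). \]
The extension is the push-out along the norm map of $1\to R_{L/F}(Z_L)\to R_{L/F}(\tilde G_L)\to R_{L/F}(G_L)\to1$. Under Shapiro's isomorphism the norm map induces corestriction, so the first arrow is $\cor_{L'/F'}\circ\delta$.
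\end{proof}

\begin{prop} \label{prop:cycle} Let $x\in G(K)$ and $\eta=\cor_{K/F}\,\delta(x)$. Then $X_\eta$ has a $K$-point and an $L$-point.
\end{prop}

\begin{proof} Take $F'=K$, so that $L'=N$. If $x'$ is the Galois conjugate of $x$, then $\eta_K=\delta(xx')$. Since $\ell$ is odd and $Z$ is killed by $2$,
\[ \cor_{N/K}\,\delta(xx')=\ell\,\eta_K=\eta_K. \]

Now take $F'=L$. A reflection in the dihedral group fixes one vertex of the $\ell$-gon and permutes the others in pairs. Hence
\[ L'\cong L\times(K\otimes_FL)^{(\ell-1)/2} \]
as an algebra over $F'$. Let $g\in G(L')$ be equal to $x$ on one of the factors $K\otimes_FL$, and to $1$ on all other factors. Corestriction commutes with base change, so $\cor_{L'/L}\,\delta(g)=(\cor_{K/F}\,\delta(x))_L=\eta_L$. In both cases Lemma \ref{lemma:criterion} applies.
\end{proof}

\section{Rational points: the lifted commutator as an obstruction} \label{sec:obstruction}

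This section chooses $G$ and $x$ so that the existence of an $F$-point on $X_\eta$ can be tested in the cohomology of a torus. The group is obtained from $G_0$ by three inner twists. None of them changes the center $Z$.

For the first twist, choose a finitely generated extension $k_1/k_0$ and a surjection $\Gal(k_1)\to\Gamma$. (For example, let $\Gamma$ permute a set of variables freely, and take the invariant field.) Twisting $G_0$, $T_0$ and $\tilde T_0$ by this cocycle gives a group $G_1$ and tori $T$ and $\tilde T$ over $k_1$. The splitting field $M$ of $T$ has Galois group $Q$ over $k_1$. By Lemma \ref{lemma:D4}, $x_0\in G_1(k_1)$ and $E\subset T(k_1)$, and
\[ \varphi=\tilde\phi(\,\cdot\,,x_0):T\to\tilde T \]
is an isomorphism over $k_1$. Left multiplication by $\O$ commutes with $Q$. Thus for every extension $k/k_1$, the group $H^1(k,T)$ is an $\O$-module. It is killed by $[M:k_1]=8$.

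\begin{defn} A triple $(k,N,c)$ is \emph{admissible} if
\begin{enumerate}
\item[(1)] $k$ is a regular extension of $k_1$;
\item[(2)] $N/k$ is a dihedral Galois extension of degree $2\ell$, with subextensions $K$ and $L$ of degrees $2$ and $\ell$;
\item[(3)] $c\in H^1(k,T)$ satisfies $(\pi c)_K=0$.
\end{enumerate}
\end{defn}

Fix an admissible triple. For the second twist, choose a cocycle $(c_\sigma)$ in $T(k_s)$ that represents $c$, and let $G$ be the twist of $(G_1)_k$ by this cocycle. The torus $T$ is unchanged, so $E\subset T(k)\subset G(k)$. The element $x_0$ need no longer be rational, but the cosets $Tx_0$ and $Tx_0^2$ in $G$, and $\tilde T\tilde x_0$ in $\tilde G$, are defined over $k$.

\begin{lemma} \label{lemma:cosets}
\begin{enumerate}
\item[(a)] The $T$-torsors $Tx_0$ and $Tx_0^2$ have classes $\pi c$ and $2c$. In particular $Tx_0$ has a $K$-point.
\item[(b)] Let $x$ be a $K$-point of $Tx_0$, and put $\eta=\cor_{K/k}\,\delta(x)\in H^1(k,Z)$. The image of $\eta$ in $H^1(k,\tilde T)$ is $\varphi_*(2c)$.
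\end{enumerate}
\end{lemma}

\begin{proof} (a) The twisted action sends $x_0^m$ to $c_\sigma x_0^mc_\sigma^{-1}=c_\sigma w^m(c_\sigma)^{-1}x_0^m$. Now $1-w=\pi$ and $1-w^2=2$.

(b) By Fact \ref{fact:twist}, the $\tilde T$-torsor $\tilde T\tilde x_0$ has class $\xi=\varphi_*(c)+z$, where $z$ is the image of a class in $H^1(k,Z)$. Thus $2\xi=\varphi_*(2c)$. A lift $\tilde x$ of $x$ is a geometric point of $\tilde T\tilde x_0$, so the cocycle $\sigma(\tilde x)\tilde x^{-1}$ represents both $\delta(x)$ and $\xi_K$. Hence $\eta$ maps to $\cor_{K/k}(\xi_K)=2\xi$.
\end{proof}

Fix $x$ and $\eta$ as in the lemma. Let $\g$ be the Lie algebra of $G$, and let $H$ be the centralizer of $E$ in $G$. No root is trivial on $E$, so the identity component of $H$ is $T$. In particular $H$ normalizes $T$. Note that $x\in H(K)$. Each $h\in H$ defines a homomorphism
\[ \kappa_h:E\to Z,\qquad \kappa_h(e)=\tilde\phi(e,h). \]

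\begin{lemma} \label{lemma:kappa} If $\kappa_h$ is trivial, then $h$ lies in $T$ or in $Tx_0^2$.
\end{lemma}

\begin{proof} By Fact \ref{fact:tori} and Lemma \ref{lemma:D4}(b), the image of $h$ in $W$ acts trivially on $\tilde T[2]$. By Lemma \ref{lemma:D4}(c), this image is $1$ or $-1=w^2$.
\end{proof}

\begin{lemma} \label{lemma:nilpotent} If $y\in\g\otimes_kL$ is a non-zero eigenvector for $E$, then $\ad(y)$ is not nilpotent.
\end{lemma}

\begin{proof} Let $\chi$ be the character by which $E$ acts on $y$. If $\chi$ is trivial, then $y$ lies in the Lie algebra of $T$, and $\ad(y)$ is semisimple and non-zero.

Otherwise, write $y=\sum y_\alpha$ over $k_s$, where $\alpha$ runs over the roots that restrict to $\chi$ and $y_\alpha\in\g_\alpha$. Choose $\alpha$ with $y_\alpha\neq0$. Since $k/k_1$ is regular and $[L:k]$ is odd, $\Gal(L)$ acts on the roots through all of $Q$, which contains $-1$. As $y$ is defined over $L$, it follows that $y_{-\alpha}\neq0$ too. If $\beta\neq\pm\alpha$ is another root that restricts to $\chi$, then $\beta\pm\alpha$ are trivial on $E$, and so are not roots. Thus $y_\beta$ commutes with the copy of $\mathfrak{sl}_2$ generated by $\g_{\pm\alpha}$. On this subalgebra $\ad(y)$ acts as $\ad(y_\alpha+y_{-\alpha})$, which is not nilpotent.
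\end{proof}

For the third twist, put
\[ F=k(t_1,t_2)\ \subset\ \hat F=k((t_1))((t_2)). \]
Let $\tau:\Gal(F)\to E$ be a surjection whose kernel fixes $F(\sqrt{t_1},\sqrt{t_2})$. Let $G^\tau$ be the twist of $G_F$ by $\tau$, and let $\delta^\tau$ be its boundary map. If $k'/k$ is finite, then $H(k')\subset G^\tau(k'F)$. For $h\in H(k')$, Fact \ref{fact:twist} gives
\begin{equation} \label{eq:boundary}
\delta^\tau(h)=\delta(h)+\kappa_h\circ\tau\qquad\text{in } H^1(k'F,Z)=\mathrm{Hom}(\Gal(k'F),Z).
\end{equation}
The last term is the restriction of a class defined over $F$. Therefore
\begin{equation} \label{eq:cor}
\cor_{k'F/F}\,\delta^\tau(h)=\big(\cor_{k'/k}\,\delta(h)\big)_F+[k':k]\,(\kappa_h\circ\tau).
\end{equation}
The purpose of this twist is that, over $L\hat F$, the points of $H$ account for all boundary classes.

\begin{prop} \label{prop:reduction} For every $g\in G^\tau(L\hat F)$ there is $h\in H(L)$ such that $\delta^\tau(g)=\delta^\tau(h)$ in $H^1(L\hat F,Z)$.
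\end{prop}

\begin{proof} Let $\Omega=L((u_1))((u_2))$, where $u_i^2=t_i$. Give $\Omega$ its natural valuation $v$, with values in the lexicographically ordered group $\Z^2$. The valuation ring $A$ is henselian, with residue field $L$. The group $\Gal(\Omega/L\hat F)$ is identified with $E$ by $\tau$. It preserves $A$, acts trivially on the residue field, and multiplies each monomial in $u_1,u_2$ by $\pm1$. The element $g$ is a point of $G(\Omega)$ such that
\begin{equation} \label{eq:invariant}
\tau_\sigma\,\sigma(g)\,\tau_\sigma^{-1}=g\qquad\text{for all }\sigma\in\Gal(\Omega/L\hat F).
\end{equation}

The first step is to show that $g\in G(A)$. Use a basis of $\g$ over $k$. Choose a monomial $m$ such that the matrix $m\,\Ad(g)$ has entries in $A$ and non-zero reduction $B\in\End(\g\otimes_kL)$. By (\ref{eq:invariant}), $\Ad(e)B\,\Ad(e)^{-1}=\pm B$ for every $e\in E$. The image of $B$ is thus stable under $E$, and contains a non-zero eigenvector $By$, with $y\in\g\otimes_kL$. The operator $\ad(By)$ is the reduction of
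\[ \ad\big(m\,\Ad(g)y\big)=m\,\Ad(g)\,\ad(y)\,\Ad(g)^{-1}, \]
which has the same characteristic polynomial as $m\,\ad(y)$. If $v(m)>0$, then $\ad(By)$ is nilpotent, contrary to Lemma \ref{lemma:nilpotent}. So $v(m)\leq0$, and $\Ad(g)$ has entries in $A$. Since $G$ is adjoint, $\Ad:G\to\mathrm{SL}(\g)$ is a closed immersion, and $g\in G(A)$.

Let $h\in G(L)$ be the reduction of $g$. Reducing (\ref{eq:invariant}) shows that $h\in H(L)$. The element $g_1=h^{-1}g$ also satisfies (\ref{eq:invariant}), and reduces to $1$. As $\tilde G\to G$ is \'etale and $A$ is henselian, $g_1$ has a unique lift to $\tilde G(A)$ that reduces to $1$. By uniqueness this lift is invariant under the twisted Galois action. Hence $\delta^\tau(g_1)=0$.
\end{proof}

Now apply Definition \ref{defn:group} to the group $G^\tau$ and the dihedral extension $NF/F$. Let $\GG$ be the resulting group, and let $X$ be the $\GG$-torsor attached to $\eta_F$.

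\begin{thm} \label{thm:obstruction} The torsor $X$ has points over $KF$ and $LF$. If it has a point over $F$, then $\varphi_*(2c)=0$ in $H^1(k,\tilde T)$, or equivalently $2c=0$.
\end{thm}

\begin{proof} Since $Z$ is killed by $2$, formula (\ref{eq:cor}) gives $\cor_{KF/F}\,\delta^\tau(x)=\eta_F$. The first assertion is then Proposition \ref{prop:cycle}.

Suppose that $X$ has an $F$-point, and hence an $\hat F$-point. By Lemma \ref{lemma:criterion} and Proposition \ref{prop:reduction}, there is $h\in H(L)$ with $\eta_{\hat F}=\cor_{L\hat F/\hat F}\,\delta^\tau(h)$. As $\ell$ is odd, (\ref{eq:cor}) turns this into
\[ \big(\eta-\cor_{L/k}\,\delta(h)\big)_{\hat F}=\kappa_h\circ\tau\qquad\text{in }\mathrm{Hom}(\Gal(\hat F),Z). \]
The left side vanishes on $\Gal(k_s\hat F)$, and $\tau$ maps this subgroup onto $E$. So $\kappa_h$ is trivial. Since $\Gal(\hat F)\to\Gal(k)$ is onto, it follows that
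\[ \eta=\cor_{L/k}\,\delta(h). \]
By Lemma \ref{lemma:kappa} there are two cases.

If $h\in T(L)$, then $\delta(h)$ maps to zero in $H^1(L,\tilde T)$. Hence $\eta$ maps to zero in $H^1(k,\tilde T)$, and $\varphi_*(2c)=0$ by Lemma \ref{lemma:cosets}(b).

If $h$ lies in $Tx_0^2$, then $(2c)_L=0$ by Lemma \ref{lemma:cosets}(a). Thus $2c$ is killed by $\ell$ as well as by $8$, and again it vanishes.

Finally, $\varphi_*(2c)=0$ is equivalent to $2c=0$ because $\varphi$ is an isomorphism.
\end{proof}

\begin{remark} The lift is essential here. The image of $\varphi_*(2c)$ in $H^1(k,T)$ is $2\pi c=\cor_{K/k}\big((\pi c)_K\big)$, which is zero for every admissible triple.
\end{remark}

\section{Constructing the class $c$} \label{sec:class}

It remains to find an admissible triple with $2c\neq0$. The class is first constructed without regard to condition (3). That condition is then imposed generically, and $2c$ is shown to survive.

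If $k$ is a regular extension of $k_1$, then $Mk/k$ has Galois group $Q$, and Hilbert's Theorem 90 gives
\[ H^1(k,T)=H^1\big(Q,\O\otimes(Mk)^\times\big). \]
Tensor products of $Q$-modules are taken over $\Z$, and $\hat H^0$ denotes Tate cohomology. Both steps of the construction rely on the following lemma.

\begin{lemma} \label{lemma:ufd} Let $Q$ act on a unique factorization domain $R$ with fraction field $\Omega$. Then the map $H^1(Q,\O\otimes R^\times)\to H^1(Q,\O\otimes\Omega^\times)$ is injective.
\end{lemma}

\begin{proof} The group $D=\Omega^\times/R^\times$ is a permutation module, with basis the principal prime ideals generated by prime elements. The kernel in question is a quotient of $\hat H^0(Q,\O\otimes D)$. By Shapiro's lemma, this is a direct sum of groups $\hat H^0(Q',\O)$ with $Q'\subset Q$. Such a group vanishes if $Q'$ is trivial. It also vanishes otherwise, since $Q'$ then contains $-1$ and has no invariants in $\O$.
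\end{proof}

\subsection{A class of order four}

The $Q$-invariant endomorphisms of the lattice $\O$ are the left multiplications by elements of $\O$, because $Q$ spans the quaternions.

\begin{lemma} \label{lemma:order} $\hat H^0(Q,\End_\Z\O)=\O/2\PP$. In particular, the class of the identity has order $4$.
\end{lemma}

\begin{proof} As $\PP$ is dual to $\O$, the group $\End_\Z\O$ is spanned by the maps $f(v)=\langle p,v\rangle\,a$ with $p\in\PP$ and $a\in\O$. The sum of the $Q$-conjugates of $f$ is
\[ v\longmapsto\sum_q f(vq^{-1})\,q=a\sum_q\langle\bar pv,q\rangle\,q=2a\bar p\,v, \]
where $q$ runs over $\pm1,\pm i,\pm j,\pm ij$. The elements $2a\bar p$ span $2\PP$.
\end{proof}

\begin{prop} \label{prop:generic} There is a finitely generated regular extension $k_2/k_1$ and a class $c\in H^1(k_2,T)$ with $2c\neq0$.
\end{prop}

\begin{proof} Let $I$ be the augmentation ideal of $\Z[Q]$, and put $\Lambda=\mathrm{Hom}(\O,\Z)\otimes I$. Tensoring $0\to I\to\Z[Q]\to\Z\to0$ with $\End_\Z\O$ gives
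\[ H^1(Q,\O\otimes\Lambda)\cong\hat H^0(Q,\End_\Z\O). \]
By Lemma \ref{lemma:order}, this group contains an element of order $4$.

Let $k_2$ be the function field of the $k_1$-torus with character lattice $\Lambda$. Then $Mk_2$ is the fraction field of the group algebra $R=M[\Lambda]$. This is a Laurent polynomial ring, and $R^\times=M^\times\times\Lambda$ as a $Q$-module. By Lemma \ref{lemma:ufd}, $H^1(Q,\O\otimes\Lambda)$ embeds in $H^1(k_2,T)$.
\end{proof}

\subsection{Splitting $\pi c$ over a quadratic extension}

\begin{prop} \label{prop:admissible} There is an admissible triple $(k,N,c)$ with $2c\neq0$ and with $k$ finitely generated over $k_0$.
\end{prop}

\begin{proof} Start with $k_2$ and $c$ as in Proposition \ref{prop:generic}. The dihedral group of order $2\ell$ acts faithfully on $N_3=k_2(z)$. It acts by $z\mapsto\zeta z$ and $z\mapsto1/z$, with $\zeta$ a primitive $\ell$-th root of unity, or by $z\mapsto z+1$ and $z\mapsto-z$ if the characteristic is $\ell$. By L\"uroth's theorem, the invariant field has the form $k_3=k_2(a)$. Lemma \ref{lemma:ufd}, applied to the polynomial ring $(Mk_2)[a]$, shows that $2c$ is still non-zero over $k_3$.

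Put $M_3=Mk_3$, and let $K_3$ be the quadratic subextension of $N_3/k_3$. As $k_2$ is algebraically closed in $N_3$, the extension $M_3K_3/k_3$ has Galois group $Q\times\Z/2$. Let $P$ be a $T$-torsor over $k_3$ with class $\pi c$, and put
\[ S=R_{K_3/k_3}(T_{K_3}),\qquad Y=R_{K_3/k_3}(P_{K_3}),\qquad k=k_3(Y). \]
Then $Y$ is an $S$-torsor, and its class is the image of $\pi c$ under the diagonal map $T\to S$. The extension $k/k_3$ is regular, so $N=N_3k$ is dihedral over $k$, with quadratic subextension $K=K_3k$. The generic point of $Y$ is a $K$-point of $P$. Thus $(k,N,c_k)$ is admissible.

Suppose that $2c$ vanishes over $k$, and let $P'$ be a $T$-torsor over $k_3$ with class $2c$. Over $M_3$, the variety $Y$ is isomorphic to $R_{M_3K_3/M_3}(\mathbb{G}_m^4)$, which is a principal open subset of affine space. Its coordinate ring $R=M_3[Y]$ is therefore a unique factorization domain. By Lemma \ref{lemma:ufd}, the class $2c$ already vanishes in $H^1(Q,\O\otimes R^\times)=H^1(Q,T(R))$. This means that there is a $k_3$-morphism $f:Y\to P'$.

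Over a separably closed field, every morphism of varieties between tori is a translate of a homomorphism. Hence there is a unique homomorphism $\psi:S\to T$ with $f(sy)=\psi(s)f(y)$, and by uniqueness it is defined over $k_3$. It follows that $[P']=\psi_*[Y]$.

The cocharacter lattice of $S$ is $\O\oplus\O$, where $Q$ acts diagonally and $\Z/2$ exchanges the summands. On cocharacters, $\psi$ must therefore have the form $(v,v')\mapsto b(v+v')$ for some $b\in\O$. Its composite with the diagonal map is $2b$. Consequently $2c=2b\pi c$ in $H^1(k_3,T)$, that is,
\[ (1-b\pi)\cdot2c=0. \]
The element $1-b\pi$ does not lie in $\PP$, so its norm is odd. Multiplying by its conjugate shows that $2c$ is killed by an odd integer. It is also killed by $8$, so $2c=0$ over $k_3$. This is a contradiction.
\end{proof}

\subsection{The counterexample}

\begin{thm} \label{thm:main} Let $F_0$ be a field of characteristic different from $2$, and let $\ell$ be an odd prime. There exist a finitely generated extension $F/F_0$, a connected semisimple $F$-group $\GG$ with $\ell$ geometric factors of type $D_4$, and a $\GG$-torsor $X$ with the following properties:
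\begin{enumerate}
\item[(a)] $X$ has a point over a separable extension of $F$ of degree $2$, and a point over a separable extension of degree $\ell$;
\item[(b)] $X$ has no $F$-point.
\end{enumerate}
In particular, Serre's question has a negative answer.
\end{thm}

\begin{proof} Let $k_0$ be an algebraic closure of $F_0$, and apply Theorem \ref{thm:obstruction} to the triple of Proposition \ref{prop:admissible}. This gives a group and a torsor satisfying (a) and (b) over $k(t_1,t_2)$. The group, the torsor, the two extensions and the two points all descend to some subfield $F\subset k(t_1,t_2)$ that is finitely generated over $F_0$. The descended torsor has no $F$-point, since it has none over the larger field.
\end{proof}

\begin{thebibliography}{ORS}

\bibitem[BM]{BM} P.~Barquero and A.~Merkurjev, \emph{Norm principle for reductive algebraic groups}, in Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002, 123--137.

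\bibitem[BL]{BL} E.~Bayer-Fluckiger and H.~W.~Lenstra, Jr., \emph{Forms in odd degree extensions and self-dual normal bases}, Amer. J. Math. 112 (1990), 359--373.

\bibitem[Bh]{Bh} N.~Bhaskhar, \emph{On Serre's injectivity question and norm principle}, Comment. Math. Helv. 91 (2016), 145--161.

\bibitem[BCM]{BCM} N.~Bhaskhar, V.~Chernousov and A.~Merkurjev, \emph{The norm principle for type $D_n$ groups over complete discretely valued fields}, Trans. Amer. Math. Soc. 372 (2019), 97--117.

\bibitem[Bl]{Bl} J.~Black, \emph{Zero cycles of degree one on principal homogeneous spaces}, J. Algebra 334 (2011), 232--246.

\bibitem[CS]{CS} V.~Chernousov and J.-P.~Serre, \emph{Lower bounds for essential dimensions via orthogonal representations}, J. Algebra 305 (2006), 1055--1070.

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. (4) 10 (1977), 175--229.

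\bibitem[CoS]{CoSl} J.~H.~Conway and N.~J.~A.~Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem[Fl]{Fl} M.~Florence, \emph{Z\'ero-cycles de degr\'e un sur les espaces homog\`enes}, Int. Math. Res. Not. 2004, no.~54, 2897--2914.

\bibitem[GS]{GS} R.~Gordon-Sarney and V.~Suresh, \emph{Totaro's question on zero cycles on torsors}, Duke Math. J. 167 (2018), 385--395.

\bibitem[Go]{Go} M.~Got\^o, \emph{A theorem on compact semi-simple groups}, J. Math. Soc. Japan 1 (1949), 270--272.

\bibitem[Kr]{Kr} D.~Krepski, \emph{Pre-quantization of the moduli space of flat $G$-bundles over a surface}, J. Geom. Phys. 58 (2008), 1624--1637.

\bibitem[Me]{Me} A.~Merkurjev, \emph{Periods of principal homogeneous spaces of algebraic tori}.

\bibitem[ORS]{ORS} D.~Ofek, Z.~Reichstein and F.~Scavia, \emph{Finite abelian subgroups of algebraic groups}, arXiv:2608.01595.

\bibitem[Pa]{Pa} R.~Parimala, \emph{Homogeneous varieties: zero-cycles of degree one versus rational points}, Asian J. Math. 9 (2005), 251--256.

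\bibitem[Pl]{Pl} V.~P.~Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976), 227--261.

\bibitem[RY]{RY} Z.~Reichstein and B.~Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, Canad. J. Math. 52 (2000), 1018--1056.

\bibitem[Sa]{Sa} J.-J.~Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981), 12--80.

\bibitem[Sc]{Sc} F.~Scavia, \emph{The norm principle for extended Clifford groups}, arXiv:2609.30607.

\bibitem[Se1]{Se62} J.-P.~Serre, \emph{Cohomologie galoisienne des groupes alg\'ebriques lin\'eaires}, Colloque sur la th\'eorie des groupes alg\'ebriques (Bruxelles, 1962), 53--68.

\bibitem[Se2]{Se95} J.-P.~Serre, \emph{Cohomologie galoisienne: progr\`es et probl\`emes}, S\'eminaire Bourbaki, Exp.~783, Ast\'erisque 227 (1995), 229--257.

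\bibitem[Se3]{SeGC} J.-P.~Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem[To]{To} B.~Totaro, \emph{Splitting fields for $E_8$-torsors}, Duke Math. J. 121 (2004), 425--455.

\end{thebibliography}

\end{document}
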